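\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\sz}{sz}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Ks}{K^{\mathrm{sep}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
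\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\hhat}{\widehat{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ns}{{}^{*}}

\title{The Zilber--Pink conjecture for powers of a Drinfeld module}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Zilber--Pink conjecture for subvarieties of any dimension in a power of a Drinfeld module of generic characteristic. Nothing is assumed about the rank, the endomorphism ring or the field of definition. The result contains a conjecture of Brownawell and Masser on the Carlitz module, as well as Denis's Mordell--Lang conjecture for powers of a Drinfeld module.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

In 1999, Bombieri, Masser and Zannier \cite{BMZ} showed that a curve in $\bG_m^g$ over $\overline{\mathbb Q}$ which lies in no translate of a proper subtorus has only finitely many points satisfying two independent multiplicative relations. Zilber \cite{Zilber} and Pink \cite{Pink} then conjectured that, for any subvariety of a semiabelian variety in characteristic $0$, finitely many of its intersections with torsion cosets contain all those of unexpectedly large dimension. For curves over $\overline{\mathbb Q}$ this was proved by Maurin \cite{Maurin} in tori and by Habegger and Pila \cite{HP} in abelian varieties. The recent preprint \cite{OAI} treats subvarieties of any dimension in abelian varieties over $\overline{\mathbb Q}$. It relies on Ax's theorem, Vojta's inequality and the product theorem, whose usual forms fail in characteristic $p$.

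In this paper we prove the conjecture when the semiabelian variety is replaced by $\bG_a^g$ with the diagonal action of an arbitrary Drinfeld module of generic characteristic (Theorem~\ref{ZP}). The proof is not effective. We do not treat products of non-isogenous Drinfeld modules; when the ranks differ, even the Manin--Mumford statement can fail for them \cite[Example 3.5]{BNS1}.

Questions of this kind go back to Denis \cite{Denis-conj}, who proposed Manin--Mumford and Mordell--Lang conjectures for Drinfeld modules. Scanlon \cite{Scanlon} proved the first for powers of one module. Binyamini, Novikov and Saettone \cite{BNS1} proved it for two modules of equal rank by point counting, and Saettone \cite{Saettone} extended this to pure uniformizable abelian Anderson modules. Cases of the second conjecture were obtained by Ghioca \cite{Gh1,Gh2} and by Ghioca and Tucker \cite{GT2}. Brownawell and Masser \cite{BM} stated the Zilber--Pink conjecture for curves in powers of the Carlitz module and proved it in the third power. In \cite{BNS2} the full conjecture is listed as a goal, already for the Carlitz module; see also the announcements in \cite{Kowalski}.

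Our proof has two parts. Consider a sequence of unlikely points $x$, of degree $D$, which escapes every proper special subvariety. We show that the height of $x$ is $O(\log D)$ (Proposition~\ref{height}). For this we differentiate along the base field, as Buium \cite{Buium} and Corvaja and Zannier \cite{CZ} do in characteristic $0$, and we eliminate the jets of low order, as in the theory of jet differentials \cite{GG}. What makes this work here is that the Taylor coefficients of a truncated Anderson generating function \cite{Anderson} are coordinates on the jets whose heights decay exponentially. We deduce their algebraic independence from Zywina's Sato--Tate theorem \cite{Zywina}. The other part shows that unlikely points of such small height cannot have $D$ conjugates (see Proposition~\ref{count}). Following Habegger \cite{Habegger} and Viada \cite{Viada}, we combine the geometry of numbers with a nearly optimal Bogomolov type estimate. We prove that estimate by adapting the determinant method of Amoroso and Viada \cite{AV}; compare \cite{AD,Galateau}.

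Section~\ref{notation} fixes the notation and ends with the statements of our results. Section~\ref{proofs} contains the proofs.

\section{Notation}\label{notation}

The letter $C$ stands for a large constant which may change from line to line. Unless we say otherwise, it depends only on $\phi$, on $K$ and on the number of coordinates.

\subsection{Drinfeld modules}\label{drin}
Let $F$ be a global function field of characteristic $p$ with constant field $\Fq$, let $\infty$ be a place of $F$, and let $A$ be the ring of elements regular away from $\infty$. Let $\bK\supset F$ be an algebraically closed field and let $\tau$ be the $q$-th power map. A \emph{Drinfeld module of generic characteristic} is a ring homomorphism $\phi:A\to\bK\{\tau\}$ such that each $\phi_a$ has constant coefficient $a$, and $\phi_a\ne a$ for some $a$. We write $\phi[\fp]$ for the torsion killed by a prime $\fp$. An \emph{algebraic submodule} of $\bG_a^g$ is a reduced closed subgroup stable under the diagonal action of $A$.

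The ring $\End(\phi)$ is an order in a finite extension of $F$ with one place above $\infty$, and $\phi$ is isogenous to a Drinfeld module for the maximal order \cite[Section 4.7]{Goss}. This will allow us to assume that $\End(\phi)=A$. We fix a nonconstant $t\in A$ and conjugate $\phi$ by a scalar so that
$$\phi_t=t+c_1\tau+\dots+c_d\tau^d,\qquad c_d=1.$$
These two normalizations are in force except in Sections~\ref{special} and~\ref{end}.

Let $|a|$ be the degree of the polynomial $\phi_a(X)$ for $a\neq0$. This defines an absolute value on the completion $F_\infty$, with $|t|=q^d$, and we give $F_\infty^g$ the maximum norm. A \emph{form} is a vector $\ell\in A^g$, viewed as the map $\ell(x)=\sum_i\phi_{\ell_i}(x_i)$. Matrices over $A$ act in the same way. We fix a basis $\omega_1=1,\omega_2,\dots$ of $A$ over $\Fq[t]$; it is also a basis of $F_\infty$ over $\Fq((1/t))$. The formal exponential and logarithm of $\phi$ satisfy
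\begin{equation}\label{explog}
\phi_a(X)=\exp_\phi(a\log_\phi X).
\end{equation}

\subsection{The base field}\label{base}
Let $L\supset F$ be a finitely generated field over which $\phi$ is defined. We work over a field $K\supset L$ with the following properties:
\begin{itemize}
\item $K$ is a function field in one variable over a countable algebraically closed field $\bF$, and $t\notin\bF$;
\item the map $\Gal(\Ks/K)\to\Gal(L^{\mathrm{sep}}/L\overline{\bF}_q)$ has open image.
\end{itemize}
To find one, take a transcendence basis $t,s_1,\dots,s_m$ of $L$ and new indeterminates $b_1,\dots,b_m$. Let $\bF$ be the algebraic closure of the field generated by the $b_i$ and the $s_i-b_it$, and put $K=L\bF$. The second property is Bertini's theorem: a geometrically irreducible cover of $\mathbb A^{m+1}$ remains geometrically irreducible over the generic line \cite[Section I.6]{Jouanolou}. Both properties pass to finite extensions of $K$.

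\subsection{Valuations and heights}
For each place $w$ of $\Kbar/\bF$, lying over the place $v$ of $K$, we normalize $|\cdot|_w$ so that $\log|x|_w=-\mathrm{ord}_v(x)$ on $K$. We use the measure on the set of all $w$ which gives mass $[K'_{v'}:K_v]/[K':K]$ to the set of those above a place $v'$ of a finite extension $K'$. A \emph{local function} is a nonnegative function of $w$ which comes from a finitely supported function on the places of some $K'$. The product formula reads $\int\log|x|_w=0$ for $x\ne0$, and the Weil height is $h(x)=\int\log^+|x|_w$.

The local and global canonical heights (see \cite{Denis,Poonen}) are
$$\hhat_w(x)=\lim_{n\to\infty}q^{-dn}\log^+|\phi_{t^n}(x)|_w,\qquad \hhat(x)=\int\hhat_w(x).$$
We have $\hhat_w(\phi_a(x))=|a|\hhat_w(x)$ and $\hhat_w(x+y)\le\max(\hhat_w(x),\hhat_w(y))$. If $B_w$ is the largest of $\log^+|t|_w$ and the $\log^+|c_l|_w$, then
\begin{equation}\label{compare}
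\bigl|\hhat_w(x)-\log^+|x|_w\bigr|\le B_w.
\end{equation}
The height of a tuple is the sum of the heights of its coordinates.

\subsection{Hasse derivatives}
Fix a separating element $u$ of $K/\bF$. There is a unique $\bF$-algebra homomorphism
$$\Ks\to\Ks[[\eps]],\qquad x\mapsto x^\eps=\sum_{n\ge0}(\partial^{(n)}x)\eps^n,$$
with $\partial^{(0)}x=x$ and $u^\eps=u+\eps$. We apply it to polynomials coefficientwise. Since $t\notin\bF$, there is an integer $\pi\ge1$ with
$$t^\eps=t+t_\pi\eps^\pi+\cdots,\qquad t_\pi\ne0.$$

\subsection{Special subvarieties}\label{special}
Here $\phi$ is any Drinfeld module of generic characteristic over $\bK$, and subvarieties are closed and irreducible. A subvariety of $\bG_a^g$ is \emph{special} if it is a component of the kernel of a matrix over $\End(\phi)$. For a subvariety $Y$, let $\rk Y$ be the rank of the $\End(\phi)$-module generated by the coordinate functions on $Y$. This is the dimension of the smallest special subvariety containing $Y$.

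\begin{definition}
The defect of $Y$ is $\df Y=\rk Y-\dim Y$. A subvariety $Y\subset X$ is atypical in $X$ if $\df Y<\df X$. It is optimal in $X$ if $\df Y'>\df Y$ whenever $Y\subsetneq Y'\subset X$.
\end{definition}

Thus, when $\rk X=g$ and $B$ is special, every component of $X\cap B$ of dimension greater than $\dim X+\dim B-g$ is atypical. Our main result is the following.

\begin{theorem}\label{ZP}
Let $\phi$ be a Drinfeld module of generic characteristic over an algebraically closed field $\bK$, and let $X\subset\bG_a^g$ be a subvariety over $\bK$. Then $X$ has only finitely many optimal subvarieties. In particular, it has only finitely many maximal atypical subvarieties.
\end{theorem}

For curves and the Carlitz module, the first corollary below is the conjecture of \cite{BM}. The second is the Mordell--Lang conjecture of \cite{Denis-conj} for powers of $\phi$.

\begin{cor}\label{nondense}
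If $X$ lies in no proper special subvariety, then the points of $X$ lying in special subvarieties of codimension greater than $\dim X$ are not Zariski dense in $X$.
\end{cor}

\begin{cor}\label{ML}
If $\Gamma\subset\bK^g$ is an $A$-submodule of finite rank, then $X\cap\Gamma$ is covered by finitely many translates of algebraic submodules, each contained in $X$.
\end{cor}

\section{Proofs of the main results}\label{proofs}

\subsection{Four facts}
Pink and R\"utsche \cite[Theorem 0.1]{PR} proved that, when $\End(\phi)=A$, the absolute Galois group of $L$ has open image in the automorphism group of the adelic Tate module of $\phi$. We need this consequence.

\begin{fact}\label{open}
For all but finitely many primes $\fp$ and every $a\in A\setminus\fp$, some automorphism of $\Kbar$ acts as $\phi_a$ on $\phi[\fp]$ and trivially on $\phi[\fp']$ for all $\fp'\ne\fp$.
\end{fact}

We also need the counterpart at $\infty$; see \cite[Sections 1.2 and 2]{Zywina}. The map $\phi$ extends to an embedding of $F_\infty$ in the skew field $\Kbar((\tau^{-1}))$. There is a series $V=1+\sum_{i\ge1}v_i\tau^{-i}$ with $v_i\in\Ks$ and $\phi_tV=V\tau^d$. For $\alpha\in F_\infty$, the element $\alpha^\natural=V^{-1}\phi_\alpha V$ lies in $\bF_{q^d}((\tau^{-1}))$, the centralizer of $\tau^d$. Let $\cD$ be the centralizer of $F_\infty^\natural$. By the double centralizer theorem, the centralizer of $\cD$ in $\kappa((\tau^{-1}))$ is $F_\infty^\natural$ for every algebraically closed field $\kappa\supset\Fq$. Zywina \cite[Theorem 1.1]{Zywina} proved that the Weil group of $L$ has open image in $\cD^\times$, the units in the image being those that come from $\Gal(L^{\mathrm{sep}}/L\overline{\bF}_q)$. By our choice of $K$ this gives:

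\begin{fact}\label{ST}
As $\sigma$ runs through any open subgroup of $\Gal(\Ks/K)$, the elements $V^{-1}\sigma(V)$ fill a neighbourhood of $1$ in $\cD$.
\end{fact}

Next comes a form of Minkowski's second theorem.

\begin{fact}\label{mink}
Let $\Lambda$ be a finitely generated torsion-free $A$-module of rank $s$. Let $N:\Lambda\to\mathbb R_{\ge0}$ be subadditive and bounded away from $0$ on $\Lambda\setminus\{0\}$, with $N(a\gamma)=|a|N(\gamma)$. Then there are independent $\gamma_1,\dots,\gamma_s\in\Lambda$ and a nonzero $b\in A$ such that
$$|b|\le C,\qquad b\Lambda\subset\sum_jA\gamma_j,\qquad \max_j|a_j|N(\gamma_j)\le CN\Bigl(\sum_ja_j\gamma_j\Bigr)$$
for all $a_j\in A$. If $\Lambda=A^s$ and $N(\ell)=|\ell M|$ with $M\in \mathrm{GL}_s(F_\infty)$, then also $\prod_jN(\gamma_j)\le C|\det M|$.
\end{fact}

\begin{proof}
The extension of $N$ to $\Lambda\otimes F_\infty$ is a norm, by the box principle. Up to a factor $C$ it is the maximum norm for a basis of largest determinant in its unit ball, so we may assume it is ultrametric. By Mahler's theorem \cite{Mahler}, $\Lambda$ has an orthogonal $\Fq[t]$-basis, with norms $N_1\le\dots\le N_{sm}$, where $m=[F:\Fq(t)]$. Choose from it $A$-independent $\gamma_j$ with $N(\gamma_j)\le N_{(j-1)m+1}$. The product of the norms of the $\omega_l\gamma_j$ is at most $C\prod N_i$. Hence their determinant $b$ satisfies $1\le|b|\le C$, and Cramer's rule gives the displayed inequality. That inequality implies $\prod N(\gamma_j)\le C|\det(\gamma_jM)|$, and $\det(\gamma_j)$ divides $b^s$.
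\end{proof}

The degree of an algebraic set $X\subset\mathbb A^g$ is the sum of the degrees of its components. It is at most $\delta^g$ if $X$ is defined by polynomials of degree at most $\delta$. Let $\cH(X;\delta)$ be the dimension of the space of functions on $X$ given by polynomials of degree at most $\delta$.

\begin{fact}\label{hilb}
We have $\cH(X;\delta)\le(\deg X)(\delta+1)^{\dim X}$ and $\cH(X;\delta)\le2^g\cH(X;\delta/2)$.
\end{fact}

The first bound follows from Chardin's \cite{Chardin}. For the second, take the standard monomials for a degree-compatible monomial order and halve their exponents, rounding down.

\subsection{Points of small height}
For $n=\sum_jn_jq^{dj}$ with $0\le n_j<q^d$, put $\Phi_n(X)=\prod_j\phi_{t^j}(X)^{n_j}$. This polynomial is monic of degree $n$, and its coefficients are $w$-integral if $B_w=0$. By \eqref{compare},
\begin{equation}\label{basis}
\log^+|\Phi_n(x)|_w\le n\hhat_w(x)+CB_w\log(n+1).
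\end{equation}

\begin{lemma}\label{approx}
Let $R$ be a matrix over $A$ with $g$ columns and rank $c$, and let $Q$ be a positive power of $|t|$. There are independent forms $\ell_1,\dots,\ell_g$ and numbers $1/Q\le\eta_1\le\dots\le\eta_g$ such that $\prod\eta_i\le CQ^{-c}$, $|\ell_i|\le Q\eta_i$, and $\hhat(\ell_i(x))\le\eta_i\hhat(x)$ for all $x\in\ker R$.
\end{lemma}

\begin{proof}
After a permutation of the coordinates, chosen according to a largest minor, the row space of $R$ is $\{(a,aM):a\in F^c\}$, where the entries of $M$ have absolute value at most $1$. Apply Fact~\ref{mink} to $N(a,a')=\max(|a|/Q,|a'-aM|)$ and let $\eta_i=N(\ell_i)$.
\end{proof}

Polynomial bounds as in (i) below are due to Bosser and Galateau \cite{BG}, and (ii) is the analog of a result of Masser \cite{Masser}. We include a proof which applies to our field $K$.

\begin{lemma}\label{lehmer}
Let $K'/K$ be an extension of degree $D$.
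\begin{enumerate}
\item[(i)] The torsion points in $K'$ are killed by a nonzero $a\in\Fq[t]$ with $|a|\le(2D)^C$. All other points of $K'$ have canonical height at least $(2D)^{-C}$.
\item[(ii)] The forms vanishing at a point $x\in K'^g$ are spanned over $F$ by those with $|\ell|\le(2D+\hhat(x))^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a place $w$ of $K'$ with $|t|_w>1$; it has mass at least $1/D$. Fix $j\le C$ with $q^{dj}\ge8$ and $j\log|t|_w\ge B_w+2$, and let $S$ be the set of $y\in K'$ with $\hhat(y)\le q^{-dj}/D$. For $y\in S$ we have $\log|\phi_{t^j}(y)|_w\le1+B_w$. By the Newton polygon, $\phi_{t^j}(X)-\phi_{t^j}(y)$ has a root with $\log|X|_w\le-1$. So $S$ is covered by $q^{dj}$ balls of radius $\exp(-1)$. Suppose $y_1,\dots,y_N\in S$ are distinct and lie in one ball. Their Vandermonde determinant equals $\det(\Phi_n(y_i))_{0\le n<N}$, so \eqref{basis} and the product formula give
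$$\frac{N(N-1)}{2D}\le\frac{N^2}{8D}+CN\log N.$$
Thus $\#S\le CD^2$. Since $S$ contains the torsion of $K'$ and all $\phi_a(y)$ with $|a|\hhat(y)\le q^{-dj}/D$, we get (i).

For (ii), apply Lemma~\ref{approx} to a maximal set of $c\ge1$ independent forms vanishing at $x$. We have $\eta_c^{g-c+1}\le C/Q$. If $Q$ is about a large fixed power of $2D+\hhat(x)$, then $\ell_1(x),\dots,\ell_c(x)$ are torsion by (i). Multiply these forms by $a$.
\end{proof}

\begin{lemma}\label{groups}
Let $Q\ge2$ and let $\Sigma\subset\bG_a^g$ be a reduced closed subgroup over $\Kbar$ of degree at most $Q$.
\begin{enumerate}
\item[(i)] If $\Sigma$ is a proper connected algebraic submodule, then it is killed by a nonzero form $\ell$ with $|\ell|\le Q^{C}$.
\item[(ii)] If $\Sigma$ contains no infinite algebraic submodule, then $\Sigma\cap\phi[\fp]^g=0$ for all but at most $C\log Q$ primes $\fp$.
\end{enumerate}
\end{lemma}

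\begin{proof}
The reduced equation $f$ of a subgroup of codimension $1$ is additive. Indeed, $f(X+Y)-f(X)-f(Y)$ vanishes for $Y$ in the subgroup and has degree less than $\deg f$ in $Y$. Using general linear projections to $\bG_a^{\dim\Sigma+1}$, we see that $\Sigma$ is defined by additive polynomials of degree at most $Q$.

(i) Projecting to suitable $\dim\Sigma+1$ coordinates, we may assume that $\Sigma$ has codimension $1$, with reduced equation $f=\sum f_i(X_i)$. Some $f_i$, say $f_1$, is separable. As $f$ is the quotient map by $\Sigma$, there are additive polynomials $\psi_b$ with $f_i\phi_b=\psi_bf_i$ for all $i$ and all $b\in A$. The finite $A$-module $\ker f_1$ is killed by a nonzero $a\in\Fq[t]$ with $|a|\le Q^d$, so $\phi_a=f'f_1$ for an additive $f'$. Then $f'\psi_b=\phi_bf'$, so each $f'f_i$ lies in $\End(\phi)=A$. The form $f'f$ is the one we want.

(ii) Let $b_i$ be finitely many ring generators of $A$. Put $\Sigma_0=\Sigma$ and $\Sigma_{j+1}=\Sigma_j\cap\bigcap_i\phi_{b_i}^{-1}(\Sigma_j)$. If $\dim\Sigma_{j+1}=\dim\Sigma_j$, then the identity component of $\Sigma_j$ is a submodule, hence trivial. So $\Sigma_g$ is finite, of order at most $(CQ)^g$, and it contains every $A$-module inside $\Sigma$.

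For each $\fp$ with $\Sigma\cap\phi[\fp]^g\ne0$, pick a nonzero $\xi_\fp$ in this intersection. Let $e(\xi)$ be the vector of all $\xi_i^{p^j}$ with $p^j\le Q$. The $e(\xi_\fp)$ are spanned by at most $C\log Q$ of them. Let $\fp$ be any other prime to which Fact~\ref{open} applies. Then $e(\phi_a(\xi_\fp))$ lies in the same span for all $a\in A$, so $\phi_a(\xi_\fp)$ satisfies the additive equations of $\Sigma$. Hence $\xi_\fp\in\Sigma_g$. The $\xi_\fp$ are independent over $\bF_p$, so there are at most $C\log Q$ such primes.
\end{proof}

We now prove the Bogomolov type estimate.

\begin{proposition}\label{bog}
Let $0<\theta<1$. There is a constant $C$, depending also on $\theta$, such that the following holds for $Q\ge C$. Let $S\subset\Kbar^g$ be a finite nonempty set of points of canonical height at most $1/Q$, lying on a hypersurface of degree at most $Q^{1-\theta}$. Then some nonzero form $\ell$ with $|\ell|\le Q^C$ is constant on a subset of $S$ with at least $Q^{-C}\#S$ elements.
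\end{proposition}

\begin{proof}
\emph{Step 1: a variety on which many points of $S$ are well spread.} Let $\cV_\delta(E)$ be the set of common zeros of the polynomials of degree at most $\delta$ vanishing on a set $E$. Put $\delta_k=Q^{1-\theta+(k-1)\theta/g}$. Suppose that $S_k\subset S$ has at least $Q^{-C}\#S$ elements and that each component of $\cV_{\delta_k}(S_k)$ meeting $S_k$ has codimension at least $k$. This holds for $S_1=S$.

Sort the points of $S_k$ into classes according to the set of components containing them. We count the classes as in \cite{RBG}. For each component $Z$, choose a polynomial of degree at most $\deg Z$ vanishing on $Z$ and nowhere on $S_k\setminus Z$. To each class attach the product of those polynomials which do not vanish on it. These products have degree at most $Q^g$, and they are linearly independent because their values on the classes form a triangular matrix. So there are at most $Q^C$ classes. Let $S_{k+1}$ be the largest.

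Either the hypothesis holds for $k+1$, or some component $Z$ of $\cV_{\delta_{k+1}}(S_{k+1})$ meeting $S_{k+1}$ has codimension $k$. In the latter case $Z$ is also a component of $\cV_{\delta_k}(S_k)$, and so it contains $S_{k+1}$. This case occurs for some $k\le g$. Write $S'=S_{k+1}$, $\delta=\delta_k$ and $\delta'=\delta Q^{\theta/g}\le Q$. Then $\deg Z\le Q^g$, every polynomial of degree at most $\delta'$ vanishing on $S'$ vanishes on $Z$, and $Z$ is a component of $\cV_\delta(Z)$.

\emph{Step 2: torsion translates.} The space of polynomials of degree at most $\delta$ vanishing on $Z+\xi$ has dimension independent of $\xi$. Hence
$$\Sigma=\{\xi:Z+\xi\subset\cV_\delta(Z)\}$$
is the group of translations preserving that space for $Z$. It is defined by equations of degree at most $\delta$. Let $G$ be the largest connected algebraic submodule in $\Sigma$. Since $Z$ is a component of $\cV_\delta(Z)$, we have $Z+G=Z$. If $\dim G=\dim Z$, then $Z$ is a coset of $G$, and Lemma~\ref{groups}(i) finishes the proof. We assume $\dim G<g-k$ and derive a contradiction.

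Choose a set $I$ of $k+1$ coordinates such that $G\cap\bG_a^I$ is finite, and put $\eta=\theta/(4dg^2)$. By Lemma~\ref{groups}(ii) applied to $\Sigma\cap\bG_a^I$, there is a prime $\fp$ with $Q^\eta\le\#(A/\fp)\le Q^{2\eta}$ such that $\Theta=\phi[\fp]^I$ meets $\Sigma$ trivially. We may also require that $\fp$ lies under a place $v$ of $K$ with $B_v=0$. Note that $\delta\,\#\Theta\le\delta'/2$. For distinct $\xi,\xi'\in\Theta$, some polynomial of degree at most $\delta$ vanishes on $Z+\xi'$ and not on $Z+\xi$. Taking products and using Fact~\ref{hilb}, we get
\begin{equation}\label{Nlarge}
N:=\cH(Z+\Theta;\delta')\ge\#\Theta\cdot\cH(Z;\delta'/2)\ge2^{-g}\,\#\Theta\cdot\cH(Z;\delta').
\end{equation}

\emph{Step 3: the determinant.} Evaluate the products $\prod_i\Phi_{n_i}(X_i)$ with $\sum n_i\le\delta'$ (columns) at the points $s+\xi$ with $s\in S'$ and $\xi\in\Theta$ (rows). By Step 1 this matrix has rank $N$. Let $\Delta$ be a nonzero minor of size $N$. By \eqref{basis},
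\begin{equation}\label{trivial}
\log|\Delta|_w\le\delta'\sum_{\text{rows}}\hhat_w(s)+CNB_w\log Q.
\end{equation}
We improve this for $w\mid v$. Let $E_w=\{\xi\in\phi[\fp]:|\xi|_w<1\}$. This is a nonzero $A/\fp$-vector space, because the reduction of $\phi$ has characteristic $\fp$. Its order $N_0\ge Q^\eta$ does not depend on $w$. Its elements have degree at most $N_0$ over $K_v$, so they satisfy $\log|\xi|_w\le-1/N_0$. Let $M$ be the largest integer with $2^{g+1}M^k\le N_0^{k+1}$.

Choose $k$ coordinate directions transverse to $Z$ at a general point. A polynomial vanishes to order $M$ along $Z$ as soon as its Hasse derivatives of order less than $M$ in these directions vanish on $Z$. In degree at most $\delta'$ this amounts to at most $M^k\cH(Z;\delta')$ linear conditions.

Group the rows of $\Delta$ into $\#\Theta/N_0^{k+1}$ blocks according to the class of $\xi$ modulo $E_w^I$, and expand $\Delta$ along these blocks. Consider a minor formed from the $N_1$ rows in the block of $\xi_0$. After a $w$-integral unimodular change of its columns, at least $N_1-M^k\cH(Z;\delta')$ of them come from $w$-integral polynomials vanishing to order $M$ along $Z+\xi_0$. By Taylor expansion at $s+\xi_0$, each of these columns gains a factor $\exp(-M/N_0)$. Summing over the blocks and using \eqref{Nlarge}, we may subtract $NM/(2N_0)$ from the right side of \eqref{trivial}.

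The places above $v$ have total mass $1$. So the product formula gives $M/(2N_0)\le1+C\log Q$. But $M/N_0\ge N_0^{1/g}/C\ge Q^{\eta/g}/C$, a contradiction for large $Q$.
\end{proof}

\begin{proposition}\label{count}
Let $\Delta\ge2$, let $X\subset\bG_a^g$ be an algebraic set over $\Kbar$ of degree at most $\Delta$, and let $R$ be a matrix over $A$ of rank $c>\dim X$. Let $S\subset X\cap\ker R$ be a finite nonempty set of points of canonical height at most $\Delta$. Then some nonzero form $\ell$ with $|\ell|\le\Delta^C$ is constant on a subset of $S$ with at least $\Delta^{-C}\#S$ elements.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{approx} with $Q$ about a large fixed power of $\Delta$, and put $\sigma=Q^{-1/(2g)}$. Consider the monomials in $\ell_1,\dots,\ell_g$ in which $\ell_i$ has exponent at most $\sigma/\eta_i$. There are at least $Q^{c-1/2}/C$ of them. They have degree at most $gQ$ in the original coordinates, and $\cH(X;gQ)\le\Delta(gQ+1)^{c-1}$. So a nontrivial linear combination of them vanishes on $X$.

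Choose $k_i\ge0$ with $Q\eta_i\le|t|^{k_i}<|t|Q\eta_i$. For each $x\in S$ choose $y\in\Kbar^g$ with $\phi_{t^{k_i}}(y_i)=\ell_i(x)$ for all $i$. The points $y$ have height at most $g\Delta/Q$ and lie on a hypersurface of degree at most $g|t|Q^{1-1/(2g)}$. Proposition~\ref{bog}, with $\theta=1/(4g)$, gives a nonzero form $\ell'$ with $|\ell'|\le Q^C$ which is constant on a proportion $Q^{-C}$ of them. If $k=\max k_i$, then $\phi_{t^k}(\ell'(y))=\ell(x)$ for a nonzero form $\ell$ with $|\ell|\le Q^C$. Finally, the fibres of $x\mapsto y$ have at most $\prod|\ell_i|\le Q^C$ elements.
\end{proof}

\subsection{Approximate division}
We turn to the tools for the height bound. Let $R$ be a $K$-algebra, let $y_\nu\in R$ be finitely many elements, and let $a_\nu\in\Fq[t]$. Write $a_{\nu,n}$ for the quotient in the Euclidean division of $a_\nu$ by $t^{n+1}$. For $1\le l\le d$ and $j\ge0$, put
\begin{equation}\label{zdef}
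x=\sum_\nu\phi_{a_\nu}(y_\nu),\qquad x^{[n]}=\sum_\nu\phi_{a_{\nu,n}}(y_\nu),\qquad z_{l,j}=\sum_{n\ge j}\binom njt^{n-j}\tau^lx^{[n]}.
\end{equation}
Thus $x^{[-1]}=x$, and $x^{[n-1]}-\phi_t(x^{[n]})$ is an $\Fq$-linear combination of the $y_\nu$. We call $j$ the \emph{level} of $z_{l,j}$.

Suppose that the Hasse derivatives of $K$ are extended to $R$. Let $\cA(j,\delta)$ be the set of polynomials of degree at most $\delta$ in the $z$'s of level at most $j$, whose coefficients are polynomials over $K$ in the $\partial^{(n)}y_\nu$ and in the Taylor coefficients of the $a_\nu(T)$ at $T=t$. We list these Taylor coefficients separately because the expressions produced by the next lemma are then the same for all choices of the $a_\nu$.

\begin{lemma}\label{taylor}
The element $x-\sum_lc_lz_{l,0}$ lies in $\cA(0,0)$. For $n,i\ge1$ we have
\begin{gather*}
\partial^{(n)}z_{l,j}\in\cA(j+n/\pi,\,q^dn),\\
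\partial^{(\pi i)}z_{l,j}-\binom{i+j}{j}t_\pi^i\,z_{l,i+j}\in\cA(i+j-1,\,q^d\pi i).
\end{gather*}
If all $y_\nu$ are replaced by $\phi_\alpha(y_\nu)$ for some $\alpha\in A$, then the new $z_{l,j}$ lies in $\cA(j,\delta)$ for some $\delta$ depending on $\alpha$.
\end{lemma}

\begin{proof}
Let $f=\sum_{n\ge0}x^{[n]}T^n$ and $s=\sum_\nu a_\nu(T)y_\nu$. A superscript $(i)$ means that the coefficients in $R$ are raised to the power $q^i$, while $T$ and $\eps$ are left alone. Then $z_{l,j}$ is the coefficient of $(T-t)^j$ in $f^{(l)}$, and
\begin{equation}\label{func}
(T-t)f+x=\sum_{l=1}^dc_lf^{(l)}+s.
\end{equation}
Setting $T=t$ gives the first assertion. Put $f_n=\partial^{(n)}f$, $\delta_0=1$, and $\delta_n=q^dn$ for $n\ge1$. We claim that for $i\ge1$ the coefficient of $(T-t)^j$ in $f_n^{(i)}$ lies in $\cA(\max(j,n/\pi),q^i\delta_n)$.

For $n=0$ this is clear if $i\le d$. For larger $i$ it follows by induction on twisting \eqref{func} by $i-d$, because $c_d=1$. Now let $n\ge1$. By \eqref{func},
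\begin{equation}\label{funceps}
(T-t^\eps)f^\eps+x^\eps=\sum_{l=1}^dc_l^\eps\sum_{m\ge0}f_m^{(l)}\eps^{mq^l}+s^\eps.
\end{equation}
Modulo $\eps^{n+1}$ only terms with $mq^l\le n$ occur on the right, and they satisfy $m<n$ and $q^l\delta_m\le\delta_n$. Setting $T=t^\eps$ and using induction on $n$, we see that the coefficients of $x^\eps$ up to $\eps^n$ lie in $\cA(n/\pi,\delta_n)$. Now twist \eqref{funceps} by $i$. The twisted factor $T-(t^\eps)^{(i)}$ is a unit in $K[[T-t,\eps]]$, since $t^{q^i}\ne t$. Dividing by it proves the claim.

The series $z_{l,j}^\eps$ is the coefficient of $(T-t^\eps)^j$ in $\sum_mf_m^{(l)}\eps^{mq^l}$. The term $m=0$ contributes $\sum_i\binom{i+j}{j}(t^\eps-t)^iz_{l,i+j}$, and the claim controls the other terms. This gives the two displayed assertions. The last assertion follows from the case $n=0$ of the claim, since the new $f$ is a $K$-linear combination of twists of $f$.
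\end{proof}

The next lemma will eliminate the variables of low level.

\begin{lemma}\label{elim}
Let $E$ be a field and let $g_1,\dots,g_e\in E[X_1,\dots,X_N]$ have degree at most $\delta$. Suppose that $g_i=S_iX_{n_i}+r_i$, where $n_1<\dots<n_e$ and $S_i,r_i$ involve only variables $X_n$ with $n<n_i$. Given any $N'\ge N-e/2$ of the variables, there is a nonzero polynomial $P$ over $E$ in these variables, of degree at most $\delta^2N^{2N/e}$, such that $(S_1\cdots S_e)^MP\in(g_1,\dots,g_e)$ for some $M$.
\end{lemma}

\begin{proof}
After inverting $S_1\cdots S_e$, the ring $E[X]/(g_1,\dots,g_e)$ becomes zero or a localization of a polynomial ring in $N-e$ variables. In the first case take $P=1$. In the second, its spectrum is dense in a geometrically integral variety of dimension $N-e$ and degree at most $\delta^e$. For $D=\lfloor\delta^2N^{2N/e}\rfloor$ we have
$$\binom{D+N'}{N'}\ge N^{-N}(D+1)^{N-e/2}>\delta^e(D+1)^{N-e},$$
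and we conclude by Fact~\ref{hilb}.
\end{proof}

\subsection{Algebraic independence}\label{indsec}
We shall work with sequences, and for this we fix a nonprincipal ultrafilter on $\mathbb N$. We write $\ns E$ for the ultrapower of $E$ and put $\Omega=\ns\Kbar$. An \emph{internal} object is a sequence of objects, taken modulo the ultrafilter; it is \emph{standard} if the sequence is constant. Heights, degrees, dimensions and ranks of internal objects are computed termwise, and $O$ and $o$ refer to the ultrafilter. Power series over $\Omega$ have standard exponents, and internal polynomials are applied to them termwise, one truncation at a time. From now on $C$ is standard and may depend on the internal data which have been fixed.

Fix an internal local function $\lambda_w$ such that $H=\int\lambda_w$ tends to infinity. An internal local function is \emph{negligible} if its integral is $o(H)$. An element $\alpha\in\Omega$ is \emph{small} if $h(\alpha)=o(H)$. The small elements form an algebraically closed field $k$. The \emph{size} $\sz(\alpha)$ is the infimum of the real numbers $\eta\ge0$ such that $\log^+|\alpha|_w\le\eta\lambda_w+\mathsf e_w$ for some negligible $\mathsf e$. We have
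$$\sz(\alpha+\beta)\le\max(\sz\alpha,\sz\beta),\qquad \sz(\alpha\beta)\le\sz\alpha+\sz\beta,\qquad\sz(\alpha^p)=p\sz\alpha.$$
Also $h(\alpha)\le(\sz\alpha+o(1))H$, and $\alpha$ is small exactly when $\sz\alpha=0$. The size of a power series is the supremum of the sizes of its coefficients.

\begin{lemma}\label{size}
Let $y$ be a power series over $k$ in $\eps$ and finitely many other variables, with constant term $y_0$, and let $N=o(H)$. For each monomial there is a negligible $\mathsf e$ such that, for all $b\in\ns(\Fq[t])$ of degree at most $N$, the coefficient $\alpha$ of this monomial in $\phi_b^\eps(y)$ satisfies
$$\log^+|\alpha|_w\le3|b|\hhat_w(y_0)+\mathsf e_w.$$
\end{lemma}

\begin{proof}
Work modulo $\eps^{m+1}$ for a fixed $m$, and enlarge $B_w$ so that it bounds $\log^+|\cdot|_w$ on all the coefficients of $\phi_t^\eps$. Then $NB_w$ bounds it on the coefficients of $b^\eps$. By \eqref{explog}, the coefficient of a fixed power of $X$ in $\phi_b(X)$ is a fixed polynomial in $b$ over $K$. So the contribution of $\phi_b^\eps(y-y_0)$ is negligible, uniformly in $b$. It remains to treat $y=y_0$, and by additivity we may take $b=t^n$.

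Put $y_j=\phi_{t^j}(y_0)$ and $Y_j=\phi_{t^j}^\eps(y_0)$. Give truncated series the norm $|\sum\alpha_i\eps^i|=\max|\alpha_i|_wr^i$, where $\log r=-(n+2q^d+1)B_w$. Let $n_1$ be the least $j\le n$ with $\hhat_w(y_j)\ge B_w$, or $n$ if there is none. For $j<n_1$ we have $\log^+|y_j|_w\le2B_w$, so that $\log|(\phi_t^\eps-\phi_t)(y_j)|\le-nB_w$. By induction, $\log|Y_j-y_j|\le(j-n)B_w$ for $j\le n_1$. Hence $\log^+|Y_{n_1}|\le\hhat_w(y_{n_1})+B_w$.

If $n_1<n$, then $\log^+|Y_j|+B_w\le3\hhat_w(y_j)$ for $j=n_1$. Each further step multiplies the left side by at most $q^d$ and the right side by exactly $q^d$. In all cases $\log^+|Y_n|\le3\hhat_w(y_n)+B_w$. Passing to coefficients costs at most $m(N+2q^d+1)B_w$, which is negligible.
\end{proof}

For the rest of this subsection we embed $\Ks$ in $k[[\eps]]$ by $c\mapsto c^\eps$, and we give $R=\Omega[[\eps]]$ the Hasse derivatives with respect to $\eps$. Suppose that we have finitely many $y_\nu\in k[[\eps]]$ and $a_{i\nu}\in\ns(\Fq[t])$, for $1\le i\le g$, with
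\begin{equation}\label{data}
\deg a_{i\nu}=o(H),\qquad|a_{i\nu}|\,\hhat_w(y_\nu(0))\le C\lambda_w.
\end{equation}
Define $x_i$, $x_i^{[n]}$ and $z_{i,l,j}$ in $R$ by \eqref{zdef}. The coefficients in Lemma~\ref{taylor} then lie in $k[[\eps]]$. By Lemma~\ref{size},
\begin{equation}\label{decay}
\sz(x_i^{[n]})\le Cq^{-dn},\qquad\sz(z_{i,l,j})\le Cq^{-dj}.
\end{equation}
More generally, the terms with $n\ge n_0$ in the definition of $z_{i,l,j}$ have a sum of size at most $Cq^{-dn_0}$. The following proposition is the heart of the height bound.

\begin{proposition}\label{indep}
Suppose that no nonzero standard form takes a small value at $(x_1(0),\dots,x_g(0))$. Then the series $z_{i,l,j}$ are algebraically independent over $k((\eps))$.
\end{proposition}

As in the proof of Siegel's theorem by Ghioca and Tucker \cite{GT1}, we pass to limits of normalized local heights, rule out close approximation, and use a place where the limit is positive.

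The internal probability measure with density $\lambda_w/H$ extends to a countably additive measure $\mathbf P$ on the set of internal places \cite{Loeb}. ``Almost all $w$'' refers to $\mathbf P$. Put
$$\|\alpha\|_w=\lim|\alpha|_w^{1/\lambda_w}\in[0,\infty]\qquad(\alpha\in\Omega).$$
If $\mathsf e$ is negligible, then $\mathsf e_w/\lambda_w\to0$ for almost all $w$. So $\log\|\alpha\|_w\le\sz\alpha$ for almost all $w$, and $\|\alpha\|_w=1$ for almost all $w$ if $\alpha\in k^\times$. Conversely, if $\alpha$ has finite size and $\|\alpha\|_w\le1$ for almost all $w$, then $\alpha$ is small. For $\alpha\ne0$, the product formula gives
\begin{equation}\label{liouville}
\int\log^+\frac1{\|\alpha\|_w}\,d\mathbf P\le\sz\alpha.
\end{equation}

Given $w$, let $\bL_0$ be the valued field $\{\|\alpha\|_w<\infty\}/\{\|\alpha\|_w=0\}$. It is perfect. On the series in $\bL_0[[\eps]]$ with bounded coefficients, the supremum of the coefficients is a multiplicative norm. Let $\bL_1\subset\bL_0((\eps))$ be their fraction field. Hasse derivatives do not increase the norm on $\bL_1$. A series of finite size has an image in $\bL_1$ for almost all $w$, and each argument below involves only countably many series.

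\begin{lemma}\label{prox}
Suppose that the $z_{i,l,j}$ are algebraically independent over $k((\eps))$, and let $P$ be a nonzero polynomial over $k[[\eps]]$. Let $\mathcal B$ be the set of $w$ with $\|z_{i,l,j}\|_w\le1$ for all $i,l,j$. Then $\|P(z)\|_w=1$ for almost all $w\in\mathcal B$.
\end{lemma}

\begin{proof}
We use induction on $\deg P$, the case of degree $0$ being clear. If all partial derivatives of $P$ vanish, then $P=\sum_{0\le i<p}\eps^iP_i^p$ and $\|P(z)\|_w=\max\|P_i(z)\|_w^p$, so the induction hypothesis applies. Otherwise, let $s$ be the largest level of a variable in which $P$ has a nonzero partial derivative, and let $S$ be that derivative. By induction $\|S(z)\|_w=1$ for almost all $w\in\mathcal B$.

Fix a power $p^b>s$. Let $j$ be a large multiple of $p^b$, so that $\binom{s+j}{s}=1$. Variables of level greater than $s$ occur in $P$ only through $p$-th powers, so they are differentiated to order at most $\pi j/p$ in $\partial^{(\pi j)}P(z)$. Therefore Lemma~\ref{taylor} gives
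$$\partial^{(\pi j)}\bigl(P(z)\bigr)=t_\pi^j\sum_{i,l}\frac{\partial P}{\partial z_{i,l,s}}(z)\,z_{i,l,s+j}+r_j(z),$$
where $r_j$ is a polynomial over $k[[\eps]]$ of degree at most $Cj$ in variables of level less than $s+j$. Order the variables by level, putting last in each level the pair $(i,l)$ which defines $S$. For large standard $m$, apply Lemma~\ref{elim} to the first $m$ of these polynomials. We get a nonzero $P'$ over $k[[\eps]]$, of degree at most $m^C$, in variables of level at least $m/(4gd)$, with $\|P'(z)\|_w\le\|P(z)\|_w$ for almost all $w\in\mathcal B$.

By hypothesis $P'(z)$ has a nonzero coefficient $\alpha$. From \eqref{liouville} and \eqref{decay} we obtain
$$\int_{\mathcal B}\log\frac1{\|P(z)\|_w}\,d\mathbf P\le\sz\alpha\le m^Cq^{-m/(4g)}.$$
The integrand is nonnegative almost everywhere. Now let $m\to\infty$.
\end{proof}

\begin{lemma}\label{discs}
Let $\bL$ be an algebraically closed nonarchimedean field with valuation ring $\cO$, and let $\kappa\subset\cO$ be a field mapping onto the residue field. Let $\Lambda_1\supset\Lambda_2\supset\cdots$ be subgroups of $\bL^N$ containing $\cO^N$, with $\sup_{a\in\Lambda_s}\|a\|\to1$. Suppose that a nonzero polynomial over $\bL$ has a zero in $a+\cO^N$ for every $a$ in some $\Lambda_s$. Then a nonzero additive polynomial over $\kappa$ maps some $\Lambda_s$ into $\cO$.
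\end{lemma}

\begin{proof}
Call a polynomial \emph{bad} if it has the stated property. For $P\ne0$, scale $P$ so that its largest coefficient has norm $1$, and let $\overline P\in\kappa[X]$ be its reduction. Then $P$ has a zero in $\cO^N$ if and only if $\overline P$ is nonconstant. If $s$ is large and $a\in\Lambda_s$, then the coefficients of $(P-\overline P)(a+X)$ have norm less than $1$, so $P(a+X)$ and $\overline P(a+X)$ have the same reduction up to a scalar. Hence the reduction of a bad polynomial is bad.

Fix a monomial order and take a bad $P\in\kappa[X]$ whose leading monomial is as small as possible. For large $s$ and $a\in\Lambda_s$, the polynomial $P(a+X)$ is bad and has the same leading term as $P$. Its reduction cannot have a smaller leading monomial, so all its coefficients lie in $\cO$. In other words, every Hasse derivative of $P$, including $P$ itself, maps $\Lambda_s$ into $\cO$. Take a nonconstant one of least degree. All its Hasse derivatives of positive order are constant, so it is additive up to a constant.
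\end{proof}

\begin{proof}[Proof of Proposition~\ref{indep}]
We use induction on $g$, starting from $g=0$. Suppose that there is a relation. If we apply a nonsingular standard matrix over $A$ to $(x_i)$, we obtain a tuple of the same kind, built from the elements $\phi_\alpha(y_\nu)$. By Lemma~\ref{taylor}, its $z$'s of level at most $j$ are polynomials over $k[[\eps]]$ in the old ones of level at most $j$. So they too satisfy a relation. We fix a relation for each of these countably many matrices, and discard in advance the null sets needed below for all of them.

\emph{Step 1: polar parts.} Since $x_1(0)$ is not small, we can choose $w$ with $\|x_1\|_w>1$. Let $\bL$ be a spherically complete, algebraically closed extension of $\bL_1$, with valuation ring $\cO$. Let $\kappa$ be a maximal subfield of $\cO$ containing $\Ks$; it maps onto the residue field. By spherical completeness, $\bL/\cO$ is a left vector space over $\bD=\kappa((\tau^{-1}))$: the partial sums of $\sum b_i\tau^{-i}x$ are the centres of nested balls whose radii tend to $1$. In $\bL/\cO$ we have $x_i^{[n]}=\phi_t^{-n-1}x_i$. Put $\zeta_i=V^{-1}x_i\in\bL/\cO$. The estimate following \eqref{decay} shows that
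\begin{equation}\label{polar}
z_{i,l,j}\equiv n_{l,j}V\zeta_i\pmod{\cO},\qquad n_{l,j}=\sum_{n\ge j}\binom njt^{n-j}\tau^l\phi_t^{-n-1}\in\bD.
\end{equation}
The series $n_{l,j}V$ has its coefficients in $\Ks$, since $\phi_t^{-1}V=V\tau^{-d}$.

We claim that for each $\varrho>1$, the class $\zeta_i$ is within distance $\varrho$ of an element of $\bL_0$. The series $\sum_{m\ge0}\tau^{-m}b_m$ with $b_m\in\Ks$ form a ring containing $V$ and $V^{-1}$. So the part $U_N$ of $\tau^NV^{-1}$ with nonnegative exponents lies in $\Ks\{\tau\}$. For every $n\ge-1$ we have $\tau^N\zeta_i=\tau^{d(n+1)}\tau^NV^{-1}x_i^{[n]}$. By \eqref{decay}, the power series
$$G_n=\tau^{d(n+1)}U_Nx_i^{[n]}$$
is within distance $C$ of $\tau^N\zeta_i$, with $C$ independent of $n$ and $N$. But $G_n$ is a series in $\eps^{q^{d(n+1)}}$. Letting $n$ grow, we see that $G_{-1}$ is within distance $C$ of its constant term. Hence $\zeta_i$ is within distance $C^{1/q^N}$ of $\bL_0$, as claimed.

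Not all $\zeta_i$ vanish. After applying one of our matrices, we may assume that $\zeta_i=0$ for $i\le g'$, where $g'<g$, and that
\begin{equation}\label{zetaind}
\zeta_{g'+1},\dots,\zeta_g\text{ are linearly independent over }F^\natural.
\end{equation}

\emph{Step 2: Galois conjugation.} Choose a countable subfield of $k((\eps))$, stable under Hasse derivatives, containing $\Ks$, the coefficients in Lemma~\ref{taylor} and the coefficients of our relation. Let $E$ be obtained from it by adjoining the $z_{i,l,j}$ with $i\le g'$. By the induction hypothesis, \eqref{polar} and Lemma~\ref{prox}, the field $E$ embeds in $\bL_1$ and is trivially valued there. It is stable under Hasse derivatives by Lemma~\ref{taylor}. Our relation becomes $P(z)=0$, where $P$ is a nonzero polynomial over $E$ and $z$ is a tuple of $N$ of the $z_{i,l,j}$ with $i>g'$.

Let $E_0=E\cap\bL_0$ be the field of constants of $E$. If $e_1,\dots,e_r\in E$ are linearly independent over $E_0$, then by the Wronskian criterion some matrix $(\partial^{(n_i)}e_j)$ is invertible over $E$. Since derivatives do not increase norms, $\|\sum b_je_j\|_w=\max\|b_j\|_w$ for all $b_j\in\bL_0$. Consequently any $E_0$-automorphism of an intermediate field $E_0\subset E'\subset E$ extends to an isometry of $\bL_0E'$ fixing $\bL_0$.

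The same criterion shows that $E_0$ and $\Ks$ are linearly disjoint over $\bF$. So the field $E_1$ generated by $E_0$, $K$ and the coefficients of $P$ meets $\Ks$ in a finite extension of $K$. Thus each $\sigma$ in an open subgroup of $\Gal(\Ks/K)$ extends to an isometry of $\bL_0E_1\Ks$ which fixes $\bL_0$ and $P$.

Let $\varrho>1$ be in the value group. By truncating the series $n_{l,j}V$ in \eqref{polar} and approximating the $\zeta_i$ by elements of $\bL_0$, we find a point $z'$ over $\bL_0\Ks$ within distance $\varrho$ of $z$, such that $\sigma(z')$ is within distance $\varrho$ of the class $(n_{l,j}\sigma(V)\zeta_i)$. Whether $P$ has a zero within distance $\varrho$ of a point depends only on the norms of its Taylor coefficients there. So $P$ has a zero within distance $\varrho$ of this class. Letting $\varrho\to1$ in the corresponding inequality between Taylor coefficients, we find a zero in the class itself.

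By Fact~\ref{ST}, it follows that $P(z+X)$ has a zero in the class $(n_{l,j}V\beta\zeta_i)$ for all $\beta\in\cD$ near $0$. Let $\Lambda_s$ be the union of these classes over the $\beta$ of order at least $s$ in $\tau^{-1}$. Lemma~\ref{discs} gives a nonzero additive polynomial over $\kappa$ mapping some $\Lambda_s$ into $\cO$. Write it as $\sum_{p^a<q}m_a^{p^a}$ with each $m_a$ linear over $\Fq$. Since $\Lambda_s$ is an $\Fq$-vector space, averaging over $\Fq^\times$ shows that each $m_a$ maps $\Lambda_s$ into $\cO$. We thus obtain $m_{i,l,j}\in\kappa\{\tau\}$, not all zero, such that the elements $\psi_i=\sum_{l,j}m_{i,l,j}n_{l,j}$ satisfy
\begin{equation}\label{psirel}
\sum_{i>g'}\psi_iV\beta\zeta_i=0\qquad\text{for all $\beta\in\cD$ of order at least $s$.}
\end{equation}

\emph{Step 3: descent to $F$.} Let $\kappa$ act on $\bD$ from the left, and let $T$ act by right multiplication by $\phi_t$. Then $\tau,\dots,\tau^d$ is a basis of $\bD$ over $\kappa((1/T))$, and of $\kappa\{\tau\}\tau$ over $\kappa[T]$. Let $M$ be its $\kappa(T)$-span. For $a\ge0$ we have
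$$\tau^an_{l,j}=(T-t^{q^a})^{-j-1}\tau^{a+l}\in M.$$
These elements are linearly independent over $\kappa$. Indeed, after dividing a relation on the left by a power of $\tau$, we may assume that it has terms with $a=0$. These have independent polar parts at $T=t$, and the other terms have none. Hence the $\psi_i$ lie in $M$ and are not all zero.

Let $\mathcal W$ be the left $\bD$-span of the row vectors $(\psi_iV\beta)_i$ in \eqref{psirel}. It is stable under right multiplication by the valuation ring of $\cD$. Being finite-dimensional, it is therefore stable under all of $\cD$; in particular it contains $(\psi_iV)_i$. The reduced echelon basis of $\mathcal W$ is unique, so it is fixed under conjugation by $\cD^\times$. Its entries therefore lie in $F_\infty^\natural$. Let $W\subset F_\infty^{g-g'}$ be the span of the corresponding vectors. Then $\sum\alpha_i^\natural\zeta_i=0$ for all $\alpha\in W$, and $(\psi_i)$ is a left $\bD$-linear combination of vectors $(\phi_{\alpha_i})$ with $\alpha\in W$.

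Through $\phi$, the space $\bD$ is a right $F_\infty$-vector space and $M$ is an $F$-subspace. The map $M\otimes_FF_\infty\to\bD$ is injective, because $F_\infty=F\otimes_{\Fq(t)}\Fq((1/t))$ and the fields $\kappa(T)$ and $\Fq((1/T))$ are linearly disjoint over $\Fq(T)$. So if we expand the vector $(\psi_i)$ in an $F$-basis of $M$, its coefficient vectors lie in $W\cap F^{g-g'}$. One of them is nonzero, contradicting \eqref{zetaind}.
\end{proof}

\subsection{The height bound}
Let $K_0\subset\Omega$ be the compositum of $K$ and $\ns\bF$. Its elements have bounded height, and it is stable under Hasse derivatives. For $x\in\Omega^g$, let $\td x$ be the transcendence degree of $K_0(x)$ over $K_0$, and let $\rk x$ be the rank of the $A$-module generated by its coordinates, computed termwise. We call $x$ \emph{free} if no nonzero standard form vanishes at $x$. Theorem~\ref{ZP} will follow from the next statement.

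\begin{theorem}\label{free}
If $x\in\Omega^g$ is free, then $\td x+\rk x\ge g$.
\end{theorem}

We need two more lemmas. An algebraic set over $K_0$ will be viewed as a sequence of algebraic sets over $K$ defined by equations of bounded degree.

\begin{lemma}\label{cut}
Let $X\subset\bG_a^g$ be an algebraic set over $K_0$, and let $Y\subset X$ be an internal subvariety on which no nonzero standard form vanishes. Then $Y$ contains a free point $x$ with $\td x\le\dim X-\dim Y$ and $\rk x\le\rk Y$.
\end{lemma}

\begin{proof}
Let $f=\dim Y$ and choose a coordinate projection to $\mathbb A^f$ which is dominant on $Y$. Termwise, the points of $Y$ lying over $\bF^f$ are Zariski dense in $Y$, and the fibres of $X$ over a dense open set have dimension at most $\dim X-f$. In the $n$-th term choose such a point over this open set, outside the kernels of those of the first $n$ forms which do not vanish on that term of $Y$. The resulting point is free and lies in a fibre defined over $K_0$.
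\end{proof}

\begin{lemma}\label{mult}
Let $y$ be an isolated solution of a system in $N$ variables over $\Kbar$, consisting of polynomials of degree at most $\delta$ and of arbitrary forms. Then the length of the local ring of the system at $y$ is bounded in terms of $\phi$, $N$ and $\delta$.
\end{lemma}

\begin{proof}
By \eqref{explog}, the completed local ring is the quotient of $\Kbar[[Y]]$ by some polynomials of degree at most $\delta$ and some $\Kbar$-linear combinations of the $\log_\phi Y_i$. Boundedly many generators suffice, so such ideals are parametrized by an affine space. The length exceeds $j$ if and only if it does so modulo $(Y)^{j+1}$, and this is a Zariski closed condition on the parameters. These closed sets decrease with $j$, so they stabilize.
\end{proof}

\begin{proposition}\label{height}
Assume that Theorem~\ref{free} holds in fewer than $g$ coordinates. Let $x\in(\ns\Ks)^g$ be free with $\td x+\rk x<g$, and let $D=[K(x):K]$. Then $\hhat(x)=O(\log2D)$.
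\end{proposition}

\begin{proof}
Put $n=\td x$ and $\rho=\rk x$, and suppose that $\log2D=o(\hhat(x))$. We use the word small relative to $H=\hhat(x)$; only the order of magnitude of $H$ matters.

\emph{Step 1: small generators.} Applying a nonsingular standard matrix to $x$ preserves our hypotheses and the order of magnitude of $H$. So we may assume that $x'=(x_1,\dots,x_{g_1})$ is small, and that no nonzero standard form in the remaining $g_2=g-g_1\ge1$ coordinates takes a small value.

Apply Fact~\ref{mink}, with $N=\hhat$, to the module generated by the $x_i$ modulo torsion; Lemma~\ref{lehmer} permits this. After multiplying $x$ by a standard element of $A$, we get
$$x_i=\xi_i+\sum_{j=1}^\rho\phi_{\alpha_{ij}}(\gamma_j),\qquad|\alpha_{ij}|\hhat(\gamma_j)\le C\hhat(x_i),$$
where the $\xi_i$ are torsion, and all these points lie in the original field $K(x)$. If some $\gamma_j$ were not small, then the column $(\alpha_{ij})_i$ would be bounded, hence standard. Applying $g-1$ independent standard forms orthogonal to it would give a free point in $\Omega^{g-1}$ with $\td\le n$ and $\rk\le\rho-1$, against our assumption. So all $\gamma_j$ are small.

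Let $y=(y_\nu)$ list the points $\phi_{\omega_l}(\gamma_j)$, the $\xi_i$, and the coordinates of $x'$. Using only entries of the first two kinds, we can write
\begin{equation}\label{expr}
x_i=\sum_\nu\phi_{a_{i\nu}}(y_\nu),\qquad a_{i\nu}\in\ns(\Fq[t]),\qquad|a_{i\nu}|\hhat(y_\nu)\le C\hhat(x_i).
\end{equation}
By Lemma~\ref{lehmer}(i), $\deg a_{i\nu}=O(\log(2DH))=o(H)$, and the $\xi_i$ are killed by a nonzero $a\in\ns(\Fq[t])$ of degree $o(H)$. We measure sizes with $\lambda_w=\sum_{i,\nu}|a_{i\nu}|\hhat_w(y_\nu)$, whose integral has the same order of magnitude as $H$.

Let $X'$ be the locus of $x'$ over $K_0$, and put $n_1=\dim X'$. Consider the following system in variables $Y=(Y_\nu)$, which is satisfied by $y$. It consists of the forms expressing the entries $\phi_{\omega_l}(\gamma_j)$ through the $\gamma_j$, the forms $\phi_a$ in the entries $\xi_i$, the relations \eqref{expr} for $i\le g_1$, and equations for $X'$. The component through $y$ of the set cut out by the forms has dimension $\rho$. It projects to a special subvariety $B'\ni x'$, with fibres of dimension $\rho-\dim B'$. By Lemma~\ref{cut} and our assumption, $X'\cap B'$ has dimension at most $n_1+\dim B'-g_1$ at $x'$. Therefore
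\begin{equation}\label{dimW}
\text{the system has dimension at most $n_1+\rho-g_1$ at $y$.}
\end{equation}

\emph{Step 2: a smooth germ through $y$.} For an internal polynomial $f\in\ns(K[Y])$, put $\widehat f=f^\eps(y+Y)\in\Omega[[\eps,Y]]$ and $\sz f=\sz\widehat f$. By Lemma~\ref{size}, all equations of the system have size $0$. Let $k_0\subset k$ be the fraction field of the ring of values at $y$ of polynomials of size $0$. If $\sz f=0$, then $\widehat f$ has coefficients in $k_0$. If $f(y)=0$, then $\widehat f$ vanishes on the arc $Y=y^\eps-y$.

Choose as many polynomials $f_1,\dots,f_s$ of size $0$ as possible which vanish at $y$ and have linearly independent gradients there with respect to $Y$. There is a real $\eta>0$ such that every element of
$$I=\{f:f(y)=0,\ \sz f\le\eta\}$$
has its gradient in the span of theirs. Otherwise, for each standard $m$ there would be an $f$ vanishing at $y$, with gradient outside the span, such that the coefficients of $\widehat f$ up to order $m$ have height at most $H/m$. By countable saturation of the ultrapower, one $f$ would serve for all $m$, contradicting the choice of $s$.

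The $\widehat f_i$ define a smooth formal germ $\cZ$ containing the arc. After renumbering, $\cZ$ is the graph of power series over $k_0$ in $\eps,Y_1,\dots,Y_e$. We claim that
\begin{equation}\label{vanish}
\widehat f\text{ vanishes on }\cZ\text{ for every }f\in I.
\end{equation}
Let $\fa\subset\Omega[[\eps,Y_1,\dots,Y_e]]$ be the ideal generated by the restrictions of these $\widehat f$ to $\cZ$. Each restriction vanishes to order at least $2$, since the differential of $\widehat f$ kills both the tangent space of $\cZ\cap\{\eps=0\}$ and the tangent to the arc. Let $J$ be the Jacobian determinant of the $f_i$ in the last $s$ variables. Cramer's rule gives derivations of $\ns(K[Y])$, combinations of $\partial/\partial u$ and the $\partial/\partial Y_\nu$ with coefficients of size $0$, which kill the $f_i$ and act on $\cZ$ as $\widehat J\partial/\partial\eps$ and $\widehat J\partial/\partial Y_j$ for $j\le e$. These derivations map $I$ into itself. So $\fa$ is a proper ideal stable under all partial derivatives. Hence it lies in the ideal $\fm^{[p]}$ generated by the $p$-th powers of the variables.

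We now use the device behind Fedder's criterion \cite{Fedder}. For $f\in I$, write
$$G=(f_1\cdots f_s)^{p-1}f=\sum_MG_M^pM,$$
where $M$ runs over the monomials in $u$ and $Y$ with exponents less than $p$. Each $G_M^p$ is a combination of iterated partial derivatives of $G$ with coefficients in $\bF_p[u,Y]$. Thus $\sz G_M\le\eta$. Moreover $\widehat G\in\fm^{[p]}$, so $G_M(y)=0$. Hence $G_M\in I$, and
$$\widehat G\in\fa^{[p]}\,\Omega[[\eps,Y]]+(\widehat f_1^{\,p},\dots,\widehat f_s^{\,p}).$$
Use $\eps,Y_1,\dots,Y_e,\widehat f_1,\dots,\widehat f_s$ as coordinates and take the coefficient of $(\widehat f_1\cdots\widehat f_s)^{p-1}$. We find that $\widehat f|_{\cZ}\in\fa^{[p]}$. So $\fa\subset\fa^{[p]}$, and $\fa=0$ by Nakayama's lemma. This proves \eqref{vanish}.

In particular, the $e$-dimensional germ $\cZ\cap\{\eps=0\}$ satisfies the system of Step 1. By \eqref{dimW}, adding at most $n_1+\rho-g_1$ affine linear equations to that system isolates $y$. By Lemma~\ref{mult} the length is then bounded, so the enlarged system generates an ideal of finite colength in $\Omega[[Y]]$. Thus $e\le n_1+\rho-g_1$. As $n+\rho<g$, we conclude that
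\begin{equation}\label{deficit}
e+1+n-n_1\le g_2.
\end{equation}

\emph{Step 3: dependence modulo high powers of $p$.} Substitute $Y_j=y_j^\eps-y_j$ in the ring $\bigcup_rk_0^{1/p^r}[[\eps,Y_1,\dots,Y_e]]$, and let $\mathcal R\subset\Omega[[\eps]]$ be the image. It is spanned over $\mathcal R^p$ by $p^{e+1}$ elements. It contains $c^\eps$ for all $c\in K_0$. Since the arc lies in $\cZ$, it also contains all $y_\nu^\eps$, and in particular $x_i^\eps$ for $i\le g_1$. Let $\mathcal R'$ be generated over $\mathcal R$ by the $x_i^\eps$ with $i>g_1$, and let $\cL$ be its fraction field. Its transcendence degree over $\mathcal R$ is at most $n-n_1$. So \eqref{deficit} gives $[\cL:\cL^p]\le p^{g_2}$.

For $i>g_1$ put
$$\chi_i=\sum_\nu\phi^\eps_{a_{i\nu}}(y_\nu)=x_i^\eps-\sum_\nu\phi^\eps_{a_{i\nu}}(y_\nu^\eps-y_\nu).$$
By \eqref{explog}, the power series $\phi^\eps_{a_{i\nu}}(Y_\nu)$ has coefficients in $k_0$. Hence $\chi_i\in\cL$. Fix $b$ with $p^b\ge8\pi(e+g)$, and let $E=\cL^{p^b}(\eps,\chi_{g_1+1},\dots,\chi_g)$. Since $\cL/E$ is finite, $[E:E^p]\le p^{g_2}$. Since $\eps\notin E^p$, one of the $\chi_i$, say $\chi_g$, lies in the field generated over $E^p$ by $\eps$ and the others. Put $E'=\cL^{p^b}(\eps,\chi_{g_1+1},\dots,\chi_{g-1})$. Then $E=E'E^p$, and by iteration $E=E'E^{p^b}=E'$. So
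\begin{equation}\label{pdep}
Q_0\chi_g=Q_1,\qquad Q_0\ne0,
\end{equation}
where $Q_0$ and $Q_1$ are polynomials in $\eps,\chi_{g_1+1},\dots,\chi_{g-1}$ whose coefficients are $p^b$-th powers of elements of $\mathcal R'$. All these elements come from power series over a single field $k_1=k_0^{1/p^r}$.

\emph{Step 4: elimination.} For $i>g_1$, let $Z_{i,l,j}\in\ns(K[Y])$ be defined by \eqref{zdef} from the $a_{i\nu}$ and the variables $Y_\nu$. Lemma~\ref{size} gives $\sz Z_{i,l,j}\le Cq^{-dj}$. Apply Lemma~\ref{taylor}, with the derivatives acting only on coefficients, and evaluate at $y$. We see that the coefficient of $\eps^N$ in $\chi_i$ is a polynomial over $k_0$, of degree at most $C(N+1)$, in the $Z_{i,l,j}(y)$ with $j\le N/\pi$. For $N=\pi j>0$ it equals $t_\pi^j\sum_lc_lZ_{i,l,j}(y)$ plus terms of lower level.

Let $n_0$ be the order of $Q_0$ in $\eps$, and let $m$ be a large standard integer. Compare the coefficients of $\eps^{\pi j+n_0}$ in \eqref{pdep} for $1\le j\le m$, leaving out the vanishing coefficients of $Q_0$ below $\eps^{n_0}$. We obtain $m$ equations over $k_1$, of degree at most $Cm$, in the following quantities, which we order as listed:
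\begin{enumerate}
\item[1.] the Hasse derivatives of $y_1,\dots,y_e$ and of the $x_i$, of order at most $(\pi m+n_0)/p^b$;
\item[2.] the $Z_{i,l,j}(y)$ with $g_1<i<g$ and $j\le m+n_0$;
\item[3.] the $Z_{g,l,j}(y)$ with $j\le m$, by increasing $j$ and then $l$.
\end{enumerate}
The $j$-th equation is linear in its last variable $Z_{g,d,j}(y)$. The coefficient of that variable is $t_\pi^j$ times the first nonzero coefficient of $Q_0$. The variables of the first kind, together with those of level less than $m/(8gd)$, number at most $m/4+C$. So Lemma~\ref{elim} gives a nonzero polynomial over $k_1$, of degree at most $m^C$, which vanishes at the $Z_{i,l,j}(y)$ of level at least $m/(8gd)$.

Raise it to the power $p^r$ and clear denominators. Its nonzero coefficients become values at $y$ of polynomials of size $0$. Replacing them by those polynomials, and the variables by the $Z_{i,l,j}$, we obtain $f\in\ns(K[Y])$ with
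$$f(y)=0,\qquad\sz f\le m^Cq^{-m/(8g)}.$$
For large $m$ we have $f\in I$, so $\widehat f$ vanishes on $\cZ$ by \eqref{vanish}.

Restrict to the arc $Y=\psi(\eps)$ of $\cZ$ on which $Y_1=\dots=Y_e=0$. It is defined over $k$. On it, the $\widehat Z_{i,l,j}$ become the series $z_{i,l,j}$ of Section~\ref{indsec} attached to the elements $y_\nu+\psi_\nu(\eps)\in k[[\eps]]$, and \eqref{data} holds. The coefficients of our polynomial become elements of $k[[\eps]]$ with nonzero constant terms. We have found a nontrivial algebraic relation among the $z_{i,l,j}$ with $i>g_1$, contradicting Proposition~\ref{indep}.
\end{proof}

The two parts of the argument can now be combined.

\begin{proof}[Proof of Theorem~\ref{free}]
The statement is unchanged by a finite extension of $K$. We use induction on $g$, the case $g=0$ being empty. Suppose that $x$ is a counterexample with $n=\td x$ as small as possible. Put $c=g-\rk x>n$, and let $X$ be the locus of $x$ over $K_0$. For every internal matrix $R$ over $A$ with $R(x)=0$, we have
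\begin{equation}\label{expected}
\dim_x(X\cap\ker R)\le\max(0,\,n-\mathrm{rank}\,R).
\end{equation}
Indeed, Lemma~\ref{cut} applied to a component of larger dimension would give a counterexample of smaller transcendence degree.

Taking $R$ of rank $c$, we see that $x$ is isolated in $X\cap\ker R$. By Lemma~\ref{mult}, the inseparable degree of $K(x)/K$ is bounded. Replacing $K$ by $K^{1/p^r}$ for a standard $r$, we may assume that $x$ is separable over $K$. Let $D=[K(x):K]$. Proposition~\ref{height} gives $\hhat(x)=O(\log2D)$. If $D$ were bounded, Lemma~\ref{lehmer}(ii) would give a nonzero standard form vanishing at $x$. So $D\to\infty$. Call a quantity \emph{moderate} if it is at most $D^{o(1)}$; for instance, $\hhat(x)$ is moderate.

Take a maximal independent family of internal forms $\ell_1,\dots,\ell_{g_0}$ such that $|\ell_i|$ and $[K(\ell_i(x)):K]$ are moderate. Let $K'$ be generated over $K$ by the $\ell_i(x)$; it has moderate degree. Let $c_0$ be the rank of the module of forms which vanish at $x$ and lie in the $F$-span of the $\ell_i$. Lemma~\ref{lehmer}(ii), applied to the point $(\ell_i(x))$, gives a matrix $R_0$ of rank $c_0$, with moderate entries and with rows in the $A$-span of the $\ell_i$, such that $R_0(x)=0$. If $c_0\ge n$, then $x$ is isolated in $X\cap\ker R_0$ by \eqref{expected}. B\'ezout's theorem would then make $D$ moderate, which is absurd. So $c_0<n$.

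Let $G$ be the common kernel of the $\ell_i$, and put
$$S=\{\sigma(x)-x:\sigma\in\Gal(\Ks/K')\}\subset G\cap(X-x).$$
The set $X\cap(x+G)$ is defined over $K'$ and lies in $\ker R_0$. By \eqref{expected}, the components of $G\cap(X-x)$ meeting $S$ have dimension at most $n-c_0$. Their total degree is moderate.

Complete the $\ell_i$ to a basis by adding $g-g_0$ coordinate forms, and project $G$ to these coordinates. The kernel of the projection is finite of moderate order. The forms vanishing at $x$ vanish on $S$, and modulo the $\ell_i$ they have rank $c-c_0$. So the image of $S$ is killed by a matrix of rank $c-c_0>n-c_0$. By Proposition~\ref{count}, there is a nonzero form $\ell$ in the $g-g_0$ coordinates, with $|\ell|$ moderate, which is constant on at least $D^{-o(1)}\#S$ points of $S$. This means that $\ell(x)$ has moderate degree over $K'$, contradicting the maximality of $\ell_1,\dots,\ell_{g_0}$.
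\end{proof}

\subsection{End of the proofs}\label{end}

\begin{proof}[Proof of Theorem~\ref{ZP}]
We first show that the union of the atypical subvarieties of $X$ is not Zariski dense in $X$. An isogeny is finite and preserves the defect of every subvariety. The same holds on $X$ for the projection to a maximal set of coordinates which are independent over $\End(\phi)$ on $X$. So we may assume that $\phi$ is normalized as in Section~\ref{drin} and that $\rk X=g$. Choose $L$ and $K$ as in Section~\ref{base} so that $X$ is defined over $L$. Each atypical subvariety lies in an atypical component of the intersection of $X$ with a special subvariety, and such components are defined over $\overline L$. We may therefore work over $\Kbar$.

No nonzero form vanishes on $X$. If the atypical subvarieties were dense, we could thus choose for each $n$ an atypical $Y_n$ on which none of the first $n$ nonzero forms vanishes. Lemma~\ref{cut}, applied to $Y=(Y_n)$, would give a free point $x$ with
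$$\td x+\rk x\le\dim X+\df Y<\dim X+\df X=g,$$
contradicting Theorem~\ref{free}.

We finish by induction on $\dim X$. An optimal $Y\ne X$ is atypical, so it lies in one of finitely many proper subvarieties of $X$, and it is optimal there. Hence there are finitely many such $Y$. Finally, a maximal atypical subvariety is optimal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{nondense}]
Each of the points in question has defect less than $g-\dim X=\df X$, so it is atypical.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ML}]
We follow the argument of Zilber \cite{Zilber} and Pink \cite{Pink}. The coordinates of the points of $\Gamma$ generate an $\End(\phi)$-module of some finite rank $s$. Let $\gamma\in\bK^s$ be a tuple of independent elements of it. For $x\in X\cap\Gamma$, the point $(x,\gamma)$ has defect $s$. So it lies in an optimal subvariety $Y\times\{\gamma\}$ of $X\times\{\gamma\}$ of defect at most $s$, and by Theorem~\ref{ZP} there are finitely many such $Y$. The smallest special subvariety containing $Y\times\{\gamma\}$ maps onto $\bG_a^s$, with fibres of dimension at most $\dim Y$. Hence $Y$ is a component of the fibre over $\gamma$, and so it is a translate of an algebraic submodule.
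\end{proof}

\end{document}
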